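\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{Boundary rigidity with partial data for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the distances between boundary points near a strictly convex point of a smooth Riemannian surface determine the metric near that point, up to isometry. We also prove that a simple metric with given boundary arclength is determined by the travel times from an arbitrarily small arc of sources. If the metric is known near the sources, a slowly convergent sequence of sources suffices. The proofs rest on a Hartogs phenomenon for fiberwise holomorphic first integrals.
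\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $(M,g)$ be a smooth compact connected Riemannian manifold with boundary, and let $d_g$ be its distance function. The \emph{boundary rigidity problem} asks whether the restriction of $d_g$ to $\partial M\times\partial M$ determines $g$, up to a diffeomorphism fixing the boundary. Michel \cite{Mi} conjectured that it does when $g$ is \emph{simple}, meaning that $\partial M$ is strictly convex, no geodesic is trapped, and there are no conjugate points. Pestov and Uhlmann \cite{PU} proved this for surfaces.

In the problem with \emph{partial data}, only some of these distances are given. Its basic form is local: do the distances between boundary points close to $p\in\partial M$ determine the metric close to $p$? For a strictly convex point in dimension at least three, Stefanov, Uhlmann and Vasy showed that they do \cite{SUV16,SUV21}. We settle the remaining case of dimension two.

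\begin{theorem}\label{thm:local}
Let $g_1,g_2$ be smooth metrics on a compact surface $M$, and assume that $\partial M$ is strictly convex at $p$ for both. Suppose that $d_{g_1}=d_{g_2}$ on $\Gamma\times\Gamma$, where $\Gamma$ is a neighborhood of $p$ in $\partial M$. Then there is a diffeomorphism $\Psi$ between two neighborhoods of $p$ in $M$, equal to the identity on the boundary, such that $\Psi^*g_1=g_2$.
\end{theorem}

The method also solves the associated linear problem, for which see \cite[Chapter 15]{PSUbook}.

\begin{theorem}\label{thm:linear}
Let $(M,g)$ be a smooth surface whose boundary is strictly convex at $p$. If $f\in C^\infty(M)$ integrates to zero over every short geodesic joining two boundary points near $p$, then $f$ vanishes near $p$.
\end{theorem}

The results in higher dimensions go back to Uhlmann and Vasy \cite{UV}. They use that every covector near $p$ is conormal to a short geodesic. On a surface, only the covectors close to the conormal of the boundary have this property, so the problem is not elliptic. To our knowledge, apart from special geometries, Theorems \ref{thm:local} and \ref{thm:linear} were known only for real-analytic metrics \cite{LSU,Kr}. Analyticity is a real issue here. Local injectivity holds for the Radon transform in the plane with a positive analytic weight \cite{BQ}, but Boman \cite{Bo} showed that it can fail with a positive smooth weight.

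Our second nonlinear result is global. It concerns travel times from a small set $E$ of sources to the whole boundary.

\begin{theorem}\label{thm:global}
Let $g_1,g_2$ be simple metrics on a surface $M$ which induce the same metric on $\partial M$. Let $E\subset\partial M$ be closed and non-empty, and suppose that $d_{g_1}=d_{g_2}$ on $E\times\partial M$. Assume one of the following:
\begin{enumerate}
\item[(i)] $E$ contains an arc;
\item[(ii)] $g_1=g_2$ in a neighborhood of $E$, and
\begin{equation}\label{eq:carleson}
\int_{\partial M}\log\dist(s,E)\,ds=-\infty .
\end{equation}
\end{enumerate}
Then $\Psi^*g_1=g_2$ for a diffeomorphism $\Psi$ of $M$ equal to the identity on $\partial M$.
\end{theorem}

Condition \eqref{eq:carleson} holds for every set of positive length. It also holds for some countable sets, such as $\{0\}\cup\{1/\log n : n\geq n_0\}$ in an arclength coordinate. It is the condition in Carleson's theorem on sets of uniqueness for holomorphic functions \cite{Ca}. We do not know whether it is optimal here. For the linear problem in the Euclidean plane, any infinite set of sources at positive distance from the convex hull of the support suffices \cite{HSSW}.

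For $E=\partial M$, Theorem \ref{thm:global} is the theorem of Pestov and Uhlmann, which we use in the last step of its proof. The earlier result with incomplete data in \cite{SU09} concerns metrics close to a generic one, and requires every covector to be conormal to an observed geodesic. That requirement fails when $E$ is small.

\subsection{Strategy}

We start from the main idea in the proof of marked length spectrum rigidity for Anosov surfaces by Guillarmou, Lefeuvre and Paternain \cite{GLP}, which in turn reinterprets \cite{PU}. A conjugacy between geodesic flows should preserve the invariant functions having only non-negative Fourier modes on the circle fibers, and these functions encode the complex structure of the surface. In \cite{GLP}, the preservation follows from tensor tomography, which needs all the geodesics.

We replace tensor tomography by a continuation principle: a first integral which is fiberwise holomorphic outside a strictly convex curve remains so across the curve (Proposition \ref{prop:hartogs}). This is a Hartogs phenomenon on the transport twistor space of \cite{BP}, although we do not use that space.

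To prove it, we construct a real first integral $h\geq0$ which is supported on the observed geodesics and whose fiber average is subharmonic. Let $\hh$ be its fiberwise holomorphic completion. Conjugating the geodesic vector field by $e^{\hh}$ produces a unitary connection whose curvature has a favorable sign in the Pestov identity. This use of holomorphic gauges comes from Paternain, Salo and Uhlmann \cite{PSU12}. Our additional observation is that the gauge can be chosen with modulus one on the unobserved geodesics. It then acts as the damping factor in Carleman's classical formula for recovering a holomorphic function from part of its boundary values.

Once the holomorphic first integrals are matched, two of them suffice to show that the conjugacy maps the pencil of geodesics through a point to another such pencil. This is a uniqueness argument for holomorphic discs in the spirit of LeBrun and Mason \cite{LM}; see \cite{BMP} for related global statements.

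\subsection{Organization of the paper}

Section \ref{sec:tools} contains the construction of holomorphic first integrals (\S\ref{ssec:integrals}), the weighted estimate (\S\ref{ssec:estimate}) and the weights (\S\ref{ssec:weights}). Theorems \ref{thm:local} and \ref{thm:linear} are proved in Section \ref{sec:local}, and Theorem \ref{thm:global} in Section \ref{sec:global}.

\section{Background and preliminary lemmas}\label{sec:tools}

\subsection{The unit tangent bundle}

We refer to \cite{PSUbook} for this material. Let $(N,g)$ be an oriented surface with curvature $K$, and let $\pi:SN\to N$ be its unit tangent bundle, with fibers $S_x$. Let $X$ generate the geodesic flow $\varphi_t$, let $V$ generate the rotations of the fibers, and put $H=[V,X]$. Then
\[
[V,H]=-X,\qquad [X,H]=KV .
\]
Integrals are taken with respect to the Liouville measure. If $N$ is compact with outer unit normal $\nu$, then
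\begin{equation}\label{eq:green}
\int_{SN}Xu=\int_{\partial SN}\langle\xi,\nu\rangle\,u,\qquad
\int_{SN}Hu=\int_{\partial SN}\langle\xi^\perp,\nu\rangle\,u .
\end{equation}

Write $u=\sum_{k\in\Z}u_k$ with $Vu_k=iku_k$. We denote partial sums by $u_{<0}$, $u_{\geq0}$, and so on. We have $X=\eta_++\eta_-$, where $\eta_\pm=\frac12(X\mp iH)$ maps mode $k$ to mode $k\pm1$. A function is \emph{even} or \emph{odd} according to the parity of its modes. It is \emph{fiberwise holomorphic} if $u_{<0}=0$. Fiberwise holomorphic functions form an algebra.

A \emph{first integral} is a smooth complex-valued function $W$ with $XW=0$. Let $\mc A(N,g)$ be the space of fiberwise holomorphic first integrals. If $W\in\mc A(N,g)$, then $\eta_-W_0=0$, which says that $W_0$ is a holomorphic function on $N$.

Small geodesic balls are simple. A simple surface $N$ is a disc, any two of its points are joined by a unique geodesic, and it lies in the interior of a larger simple surface. It follows that $X$ is onto on $C^\infty(SN)$, and that there is a real $r\in C^\infty(SN)$ with
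\begin{equation}\label{eq:riccati}
Xr+r^2+K=0 .
\end{equation}
The \emph{scattering relation} $\alpha$ is the smooth involution of $\partial SN$ which exchanges the velocities at the two ends of each maximal geodesic. We use three known results.

\begin{theorem}\label{thm:known}
Let $(N,g)$ be a simple surface.
\begin{enumerate}
\item[(a)] \cite[Theorem 4.1]{PSU12} If $f\in C^\infty(SN)$ has only the modes $-1,0,1$, then $f=Xu$ for a smooth fiberwise holomorphic $u$.
\item[(b)] \cite[Lemma 1.1]{PU} Every smooth $\alpha$-invariant function on $\partial SN$ extends to a first integral.
\item[(c)] \cite[Theorem 1.1]{PU} A simple metric with the same boundary distances as $g$ is isometric to $g$ by a diffeomorphism fixing the boundary.
\end{enumerate}
\end{theorem}

\subsection{Fiberwise holomorphic first integrals}\label{ssec:integrals}

\begin{lemma}\label{lem:solve}
Let $N$ be simple. There are $l$ and $C$ such that every $f\in C^\infty(SN)$ with $f_{<-1}=0$ can be written $f=Xu$, where $u$ is smooth, fiberwise holomorphic and $\|u\|_{C^1}\leq C\|f\|_{C^l}$.
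\end{lemma}

\begin{proof}
If $Xv=f$, then $X(v_{\geq0})-f$ has only the modes $-1$ and $0$. Theorem \ref{thm:known}(a) therefore provides a fiberwise holomorphic solution. The bound follows from the open mapping theorem for Fr\'echet spaces.
\end{proof}

\begin{lemma}\label{lem:separate}
If $N$ is simple, then $\mc A(N,g)$ separates the oriented maximal geodesics of $N$.
\end{lemma}

\begin{proof}
Place $N$ in the interior of a simple surface $N'$. Let $\sigma:SN\to\partial N'\simeq\R/2\pi\Z$ be the backward endpoint of the geodesic. It is smooth and invariant by the flow. Since there are no conjugate points, we may orient $\partial N'$ so that $V\sigma>0$.

Given two geodesics, choose a first integral $\chi$ equal to $1$ on one and to $0$ on the other, and put $w^n=\chi e^{in\sigma}$. By non-stationary phase in the fibers, $w^n_{<0}\to0$ in $C^\infty$ as $n\to+\infty$. Hence $X(w^n_{\geq0})\to0$ in $C^\infty$. Correcting $w^n_{\geq0}$ by Lemma \ref{lem:solve}, we obtain $W^n\in\mc A(N,g)$ with $W^n-w^n\to0$ uniformly. For large $n$, $W^n$ separates the two geodesics.
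\end{proof}

Near an interior point $p$, choose a complex coordinate $z$ with $z(p)=0$ and $g=e^{2\lambda}|dz|^2$, where $\lambda=O(|z|^2)$. Write unit vectors as $e^{-\lambda}\mu$, with $\mu=e^{i\theta}$.

\begin{lemma}\label{lem:coordinates}
For every $\eps>0$, there are fiberwise holomorphic first integrals $\zeta$ and $q$ over a neighborhood of $p$, with $\zeta$ odd and $q$ even, whose $1$-jets along $S_p$ are within $\eps$ of those of $\mu$ and $z-\mu^2\bar z$, respectively.
\end{lemma}

\begin{proof}
On Laurent polynomials in $\mu$,
\[
\mu e^{\lambda}X=\partial_{\bar z}+\mu^2\partial_z+(\lambda_{\bar z}-\mu^2\lambda_z)\,\mu\partial_\mu .
\]
We can thus solve $Xu=0$ in formal power series in $(z,\bar z)$, by induction on the power of $\bar z$, with $u=\mu$ or $u=z$ at $\bar z=0$. The coefficients are polynomials in $\mu$, odd in the first case and even in the second. The solutions are $\mu+O(|z|^2)$ and $z-\mu^2\bar z+O(|z|^2)$.

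Fix a small ball $N$ about $p$, and let $l$ be as in Lemma \ref{lem:solve}. Let $u$ be one of the two series, truncated at a degree $m>l+1$. Then $(Xu)_{<-1}=0$ and $Xu=O(|z|^m)$. If $\chi\in C_c^\infty(\mathbb C)$ equals $1$ near $0$, then $\chi(z/\delta)Xu\to0$ in $C^l$ as $\delta\to0$. Hence $\chi(z/\delta)Xu=Xv^\delta$, where $v^\delta$ is fiberwise holomorphic and tends to $0$ in $C^1$. We may take $v^\delta$ of the same parity as $u$. For small $\delta$, the function $u-v^\delta$ has the required properties near $S_p$.
\end{proof}

\subsection{The weighted estimate}\label{ssec:estimate}

A \emph{weight} on $N$ is an even real first integral $h\geq0$ such that $\Delta h_0\geq0$. Its \emph{completion} is
\[
\hh=h_0+2\sum_{k>0}h_k .
\]
This function is smooth and fiberwise holomorphic, and $\re\hh=h$.

\begin{proposition}\label{prop:estimate}
Let $N$ be simple, $h$ a weight and $W$ a first integral. Put
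\[
U=(e^{\hh}W)_{<0},\qquad F=e^{\hh}X(e^{-\hh}U).
\]
Then $F=F_0+F_{-1}$ and
\[
\|F\|_{L^2(SN)}\leq C\,(1+\|dh_0\|_{L^\infty})\,\|U\|_{H^1(\partial SN)},
\]
where $C$ depends only on $(N,g)$.
\end{proposition}

\begin{proof}
Since $Xh=0$, we have $X(h_{>0})=\eta_-h_2=-\eta_+h_0$. Therefore $X\hh=(\eta_--\eta_+)h_0=iHh_0$. Set
\[
\XX=e^{\hh}Xe^{-\hh}=X-i(Hh_0),\qquad \HH=[V,\XX]=H+i(Xh_0).
\]
These operators are formally skew-adjoint, and
\[
[V,\HH]=-\XX,\qquad [\XX,\HH]=KV+i\Delta h_0 .
\]
The operator $\XX$ shifts modes by $\pm1$ and annihilates $e^{\hh}W$. Thus $F=\XX U=-\XX\big((e^{\hh}W)_{\geq0}\big)$ has only the modes $0$ and $-1$.

We derive the Pestov identity with its boundary term. Put $Y=VU$. Since $VF=\XX Y+\HH U$,
\[
\|VF\|^2=\|\XX Y\|^2+\re(\HH U,\XX Y)+\re(\HH U,VF).
\]
Integrating by parts with \eqref{eq:green} and using the commutators, we find
\begin{align*}
(\HH U,VF)&=\|F\|^2-(\HH Y,F),\\
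(\HH U,\XX Y)&=(F,\HH Y)-(KY,Y)-(i\Delta h_0\,U,Y)+B,
\end{align*}
where
\[
B=\int_{\partial SN}\big(\langle\xi,\nu\rangle\,\HH U-\langle\xi^\perp,\nu\rangle\,\XX U\big)\,\overline Y .
\]
The vector field $\langle\xi,\nu\rangle H-\langle\xi^\perp,\nu\rangle X$ projects to $\nu^\perp$, so it is tangent to $\partial SN$. Hence $|B|\leq C\mc M$, where
\[
\mc M=(1+\|dh_0\|_{L^\infty})\,\|U\|^2_{H^1(\partial SN)} .
\]
Combining these identities gives
\[
\|VF\|^2-\|F\|^2=\|\XX Y\|^2-(KY,Y)-(i\Delta h_0\,U,Y)+\re B .
\]
The left side equals $-\|F_0\|^2\leq0$. Moreover,
\[
-(i\Delta h_0\,U,Y)=\sum_{k<0}|k|\,(\Delta h_0\,U_k,U_k)\geq0 .
\]
It follows that $\|\XX Y\|^2-(KY,Y)\leq C\mc M$.

By \eqref{eq:riccati}, $|(\XX-r)Y|^2=|\XX Y|^2-K|Y|^2-X(r|Y|^2)$. Therefore $\|(\XX-r)Y\|^2\leq C\mc M$. Choose a smooth real function $b$ with $Xb=1-2r$. Integrating
\[
X(e^b|Y|^2)=e^b\big(|Y|^2+2\re\big(\overline Y(\XX-r)Y\big)\big)
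\]
yields $\|Y\|^2\leq C\mc M$, and so $\|\XX Y\|^2\leq C\mc M$. Finally, $U_0=U_1=0$ gives $(\XX Y)_0=-iF_0$ and $(\XX Y)_{-1}=-2iF_{-1}$. Thus $\|F\|\leq\|\XX Y\|$.
\end{proof}

The next lemma provides the gain which will compensate for the polynomial losses in this estimate.

\begin{lemma}\label{lem:decay}
Let $h$ be a weight with $h_0(x)\geq\tau>0$. For all $m\geq1$ and $\chi\in C^\infty(S_x)$,
\[
\|(e^{-\hh}\chi)_{\leq1}\|_{L^2(S_x)}\leq C_m\,\tau^{-m}\,\|\chi\|_{C^{m+2}(S_x)} .
\]
\end{lemma}

\begin{proof}
On $S_x$, write $e^{-\hh}=\sum_{j\geq0}c_j\mu^j$, and extend it to the unit disc. Since $h\geq0$, Harnack's inequality gives $\re\hh\geq\tau(1-\rho)/2$ on $|\mu|=\rho$. Cauchy's estimate with $\rho=j/(j+1)$ yields
\[
|c_j|\leq e^{1-\tau/(2j+2)}\leq C_m(j+1)^m\tau^{-m}.
\]
Now $(e^{-\hh}\chi)_{\leq1}=\sum_jc_j\mu^j\chi_{\leq1-j}$, and $\|\chi_{\leq1-j}\|_{L^2}\leq C_m(j+1)^{-m-2}\|\chi\|_{C^{m+2}}$. Summing over $j$ proves the claim.
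\end{proof}

\subsection{Weights supported on a fan}\label{ssec:weights}

Let $N\subset N'$ be simple surfaces, and let $A\subset\partial N'$ be a closed arc disjoint from $N$. The boundaries of $N$ and $N'$ may meet elsewhere.

For $s\in A$ and $x\in N$, consider the geodesic from $s$ to $x$. Let $\psi(s,x)\in(-\frac\pi2,\frac\pi2)$ be its angle with the inner normal at $s$, with either sign convention. Let $\xi(s,x)\in S_x$ be its velocity at $x$. These maps are smooth. Since there are no conjugate points and the geodesic is transverse to $\partial N'$, we have $d_x\psi\neq0$ and
\[
J(s,x):=|\partial_s\xi(s,x)|>0 .
\]
In particular, $(s,x)\mapsto\xi(s,x)$ embeds $A\times N$ in $SN$.

Fix $\psi_0\in[-\pi,0)$ and $\kappa>0$, and put
\[
\beta(\psi)=\tfrac14e^{-\kappa/(\psi-\psi_0)}\ \text{ for }\psi>\psi_0,\qquad\beta(\psi)=0\ \text{ otherwise}.
\]
Let $a\geq0$ be smooth and supported in the interior of $A$. Define a function on $SN$ to be $a(s)\beta(\psi(s,x))$ at $\xi(s,x)$, and $0$ at all other vectors. Let $h^a$ be the sum of this function and its composition with $\xi\mapsto-\xi$. Then $h^a$ is a non-negative even first integral, and
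\begin{equation}\label{eq:average}
h^a_0(x)=\frac1\pi\int_Aa(s)\,\beta(\psi(s,x))\,J(s,x)\,ds .
\end{equation}

\begin{lemma}\label{lem:weight}
If $\kappa$ is large enough, then $h^a$ is a weight for every such $a$, and $\|h^a_0\|_{C^1}\leq C\|a\|_{L^1}$.
\end{lemma}

\begin{proof}
Put $t=\psi-\psi_0$. For $0<t<2\pi$, we have $\beta'/\beta=\kappa/t^2$ and $\beta''/\beta=(\kappa/t^2)^2(1-2t/\kappa)$. So the ratio $\beta''/(\beta'+\beta)$ tends uniformly to infinity with $\kappa$. Consequently
\[
\Delta_x\big(\beta(\psi)J\big)=\beta''(\psi)\,|d_x\psi|^2J+O\big(\beta'(\psi)+\beta(\psi)\big)\geq0
\]
for large $\kappa$. Both claims now follow from \eqref{eq:average}.
\end{proof}

From now on, $\kappa$ is always chosen in this way.

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

In this section, we work in an oriented neighborhood of $p$ in an extension of $M$. The \emph{exterior} is the complement of $M$ in this neighborhood. The main step is the following.

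\begin{proposition}\label{prop:hartogs}
Assume that $\partial M$ is strictly convex at $p$. Let $W$ be a first integral defined near $S_p$ and fiberwise holomorphic over the exterior. Then $W$ is fiberwise holomorphic over a neighborhood of $p$.
\end{proposition}

We will use two consequences of strict convexity. First, for every $\xi\in S_p$, there are arbitrarily small $t\in\R$ such that $\pi\varphi_t(\xi)$ is exterior. Second, a short geodesic segment near $p$ meets $M$ in a connected set.

\subsection{Continuation across a convex curve}

\begin{proof}[Proof of Proposition \ref{prop:hartogs}]
Choose small concentric balls $N\Subset N'$ about $p$, over which $W$ is defined. Let $s_0\in\partial N'$ be an endpoint of the geodesic tangent to $\partial M$ at $p$. By strict convexity, $(M\cap N')\setminus\{p\}$ lies strictly on one side of this geodesic. With the appropriate sign convention in \S\ref{ssec:weights}, we thus have $\psi(s_0,p)=0$ and $\psi(s_0,\cdot)<0$ on the compact set $M\cap\partial N$. Choose $\psi_0<0$ and a short arc $A$ about $s_0$ such that
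\[
\psi(s,x)<\psi_0<\psi(s,p)\qquad\text{for all }s\in A,\ x\in M\cap\partial N .
\]
Take $a\not\equiv0$ and put $h=h^a$. Then $h$, and hence $\hh$, vanishes on the fibers over $M\cap\partial N$. By \eqref{eq:average}, $h_0\geq c>0$ on a neighborhood $B\Subset N$ of $p$.

For $\tau\geq1$, let $U^\tau$ and $F^\tau$ be given by Proposition \ref{prop:estimate} for the weight $\tau h$. Over the exterior, $U^\tau=W_{<0}=0$. Over $M\cap\partial N$, we have $U^\tau=W_{<0}$ because $\hh=0$ there. So the boundary value of $U^\tau$ is independent of $\tau$, and $\|F^\tau\|\leq C\tau$.

Put $D^\tau=e^{-\tau\hh}U^\tau$. Since $F^\tau$ has only the modes $0$ and $-1$, Lemma \ref{lem:decay} shows that for every $\chi\in C_c^\infty(SB)$,
\begin{equation}\label{eq:weak}
\int D^\tau X\chi=-\int F^\tau\,(e^{-\tau\hh}\chi)_{\leq1}\longrightarrow0\qquad(\tau\to\infty).
\end{equation}

Let $\xi\in S_p$. Choose $t$ such that $\pi\varphi_t(\xi)$ is exterior and the orbit from $\xi$ to $\varphi_t(\xi)$ stays over $B$. If $f$ is smooth and supported close enough to $\xi$, then
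\[
f=f\circ\varphi_{-t}+X\chi,\qquad\chi=\int_0^tf\circ\varphi_{-t'}\,dt'\in C_c^\infty(SB),
\]
and $f\circ\varphi_{-t}$ is supported over the exterior, where $D^\tau=0$. By \eqref{eq:weak}, $\int D^\tau f\to0$. A partition of unity shows that $D^\tau\to0$ as distributions over a neighborhood of $p$.

There, $W$ is the distributional limit of the fiberwise holomorphic functions
\[
W-D^\tau=e^{-\tau\hh}(e^{\tau\hh}W)_{\geq0}.
\]
It is therefore fiberwise holomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
We may assume that $f$ is real. Let $\rho$ be the distance to $\partial M$. If $f=b\rho^k+O(\rho^{k+1})$, with $b$ a function on the boundary, then the integral of $f$ over a chord of length $\ell\to0$ issued from $x$ is $c(x)\ell^{2k+1}(b(x)+o(1))$, where $c(x)>0$. Hence $f$ vanishes to infinite order on $\partial M$ near $p$. Extend it by zero.

For $\xi$ near $S_p$, put $u(\xi)=-\int_0^tf(\pi\varphi_{t'}\xi)\,dt'$, where $t$ is small and $\pi\varphi_t(\xi)$ is exterior. By hypothesis, this does not depend on $t$. So $u$ is smooth and real, it vanishes over the exterior, and $Xu=f$.

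Let $v$ be a fiberwise holomorphic solution of $Xv=f$ over a small ball. Proposition \ref{prop:hartogs} applies to $v-u$, and shows that $u$ is fiberwise holomorphic near $p$. Being real, $u$ equals $u_0$ there. Then $f=Xu_0$ is both even and odd, so it vanishes near $p$.
\end{proof}

\subsection{The conjugacy}

Assume the hypotheses of Theorem \ref{thm:local}. We first recall the boundary determination of \cite{LSU}. After a local diffeomorphism fixing the boundary, $g_i=d\rho^2+G_i(\rho,s)\,ds^2$ near $p$. Suppose that $G_1-G_2=b(s)\rho^k+O(\rho^{k+1})$ with $k\geq0$ and, say, $b(s_1)>0$. Then the short $g_1$-chords near $s_1$ are strictly shorter for $g_2$, which contradicts $d_{g_1}=d_{g_2}$. By induction, the two metrics agree to infinite order on $\partial M$ near $p$. We may therefore extend them smoothly so that they coincide on the exterior.

For $x\neq y$ in $\partial M$ near $p$, the short $g_i$-chord from $x$ to $y$ has length $d_{g_i}(x,y)$. The tangential components of its initial and final velocities are $-\partial_xd_{g_i}$ and $\partial_yd_{g_i}$. So the two chords have the same length and the same velocities at their ends.

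For a $g_2$-unit vector $\xi$ near $S_p$, put
\[
\phi(\xi)=\varphi^{g_1}_{-t}\circ\varphi^{g_2}_t(\xi),
\]
where $t$ is small and $\pi\varphi^{g_2}_t(\xi)$ is exterior. By the previous paragraph, this is independent of $t$. Hence $\phi$ is smooth, intertwines the two flows locally, and commutes with $\xi\mapsto-\xi$. It is the identity over the exterior, and by continuity on $S_p$. Proposition \ref{prop:hartogs}, applied to $g_2$, now gives the local counterpart of \cite[Proposition 3.2]{GLP}.

\begin{corollary}\label{cor:pullback}
If $W$ is a fiberwise holomorphic first integral of $g_1$ near $S_p$, then $W\circ\phi$ is a fiberwise holomorphic first integral of $g_2$ near $S_p$.
\end{corollary}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Take the coordinate $z$ and the functions $\zeta,q$ of Lemma \ref{lem:coordinates} for $g_1$, with $\eps$ a small absolute constant. By Corollary \ref{cor:pullback}, $\zeta'=\zeta\circ\phi$ and $q'=q\circ\phi$ are fiberwise holomorphic first integrals of $g_2$. They are respectively odd and even.

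The functions $q_0$ and $q_0'$ are holomorphic for $g_1$ and $g_2$, respectively. They agree on the exterior, and $dq_0(p)$ is close to $dz$. Therefore
\[
\Psi=q_0^{-1}\circ q_0'
\]
is a local diffeomorphism, conformal from $g_2$ to $g_1$, and equal to the identity on the closure of the exterior. We will show that it maps geodesics to geodesics.

Fix $y$ close to $p$ and put $x=\Psi(y)$. For small real $P$, let $\Lambda(\theta,P)$ be the $g_1$-unit vector with argument $\theta$ at the point $z(x)+iPe^{i\theta}$. This is a cross-section of the $g_1$-flow, and $\{P=0\}$ is the fiber over $x$.

Parametrize the $g_2$-fiber over $y$ by its angle $\theta$, measured from $\partial_{\re z}$. Apply $\phi$, and then flow for a short time to reach the cross-section. We obtain a closed curve
\[
\theta\mapsto\Lambda\big(\theta+\vartheta(\theta),P(\theta)\big),
\]
where the real functions $\vartheta$ and $P$ tend to $0$ uniformly as $y\to p$. After a small rotation of the origin of angles over $y$, we may assume that $\vartheta$ has mean zero.

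Since $\zeta$ and $q$ are first integrals,
\[
\zeta'(y,\theta)-\zeta(x,\theta)=\zeta\circ\Lambda(\theta+\vartheta,P)-\zeta\circ\Lambda(\theta,0),
\]
and similarly for $q$. When $x=p$, the model functions $\mu$ and $z-\mu^2\bar z$ restrict on the cross-section to $e^{i\theta}$ and $2iPe^{i\theta}$. So for $y$ close enough to $p$, the mean value theorem gives
\begin{align}
e^{-i\theta}\big(\zeta'(y,\theta)-\zeta(x,\theta)\big)&=i\vartheta+O\big(\eps(|\vartheta|+|P|)\big),\label{eq:zeta}\\
e^{-i\theta}\big(q'(y,\theta)-q(x,\theta)\big)&=2iP+O\big(\eps(|\vartheta|+|P|)\big),\label{eq:q}
\end{align}
with absolute constants.

The left side of \eqref{eq:zeta} has no negative modes, because $\zeta$ and $\zeta'$ are odd and fiberwise holomorphic. The left side of \eqref{eq:q} has only positive modes, because $q$ and $q'$ are even and fiberwise holomorphic, and $q'_0(y)=q_0(x)$. As $\vartheta$ and $P$ are real and $\vartheta$ has mean zero, projecting onto the missing modes yields
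\[
\|\vartheta\|_{L^2}+\|P\|_{L^2}\leq C\eps\big(\|\vartheta\|_{L^2}+\|P\|_{L^2}\big).
\]
Choosing $C\eps<1$, we get $P=0$.

Thus $\phi$ sends every $g_2$-geodesic through $y$ to a $g_1$-geodesic through $\Psi(y)$. Letting $y$ move along a geodesic, we see that $\Psi$ maps $g_2$-geodesics to unparametrized $g_1$-geodesics.

Write $\Psi^*g_1=e^{2f}g_2$. Along a $g_2$-geodesic, the geodesic curvature for $e^{2f}g_2$ is a non-zero multiple of the normal derivative of $f$. Hence $df=0$ near $p$. Since $f=0$ on the exterior, $\Psi$ is an isometry. It fixes the closure of the exterior pointwise, so it preserves $M$.
\end{proof}

\section{Proof of Theorem \ref{thm:global}}\label{sec:global}

Over $\partial M$, identify the unit tangent bundles of $g_1$ and $g_2$ by the isometry which fixes $T\partial M$ and matches the inner normals. Let $\alpha_1,\alpha_2$ be the two scattering relations. We will prove the following.

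\begin{proposition}\label{prop:global}
Under the hypotheses of Theorem \ref{thm:global}(ii), every $W\in\mc A(M,g_1)$ satisfies $W\circ\alpha_2=W$ on $\partial SM$.
\end{proposition}

Let us first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:global}]
In case (i), apply Theorem \ref{thm:local} at an interior point of $E$. The germ of the resulting isometry extends to a diffeomorphism of $M$ fixing $\partial M$. Pulling back $g_1$ and replacing $E$ by a short arc, we are in case (ii).

In case (ii), Proposition \ref{prop:global} and Lemma \ref{lem:separate} show that $\xi$ and $\alpha_2(\xi)$ always lie on the same oriented $g_1$-geodesic. Hence $\alpha_1=\alpha_2$. The differential of $d_{g_i}$ on $\partial M\times\partial M$ is determined by $\alpha_i$ away from the diagonal. So $d_{g_1}=d_{g_2}$ on $\partial M\times\partial M$, and Theorem \ref{thm:known}(c) applies.
\end{proof}

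In the rest of this section, geodesics, fibers and first integrals refer to $g_2$ unless stated otherwise.

\subsection{The sources}

By compactness, there is a point of $E$ such that the integral \eqref{eq:carleson} diverges on each of its neighborhoods. Replace $E$ by its intersection with a short closed arc about this point. Let $A$ be a slightly larger closed arc containing $E$ in its interior.

Push $\partial M$ inward, by an amount small in $C^2$, along a neighborhood of $A$. This gives a simple surface $N\subset M$, disjoint from $A$, such that $g_1=g_2$ near $\overline{M\setminus N}$. Every geodesic of $M$ meets $N$ in a connected set.

For $s\in\partial M$, let $\omega(s)$ be the infimum of the radii of the arcs centered at $s$ which contain five points of $E$. Replace this value by $1$ if it is larger. The function $\omega$ is $1$-Lipschitz, and $\omega(s)\geq\min(1,\dist(s,E))$.

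\begin{lemma}\label{lem:dyadic}
We have $\sum_{j\geq1}|\{\omega\leq2^{-j}\}|=\infty$.
\end{lemma}

\begin{proof}
Consider the dyadic subdivisions, into half-open arcs, of an arc of length a power of $2$ containing $E$. By \eqref{eq:carleson}, the total length of the dyadic arcs meeting $E$ is infinite.

Call a dyadic arc \emph{heavy} if it contains at least five points of $E$, and \emph{light} otherwise. Each light arc lies in a maximal light arc $I$, whose parent is heavy. The dyadic subarcs of $I$ meeting $E$ have total length at most $8|I|$. Hence the heavy arcs also have infinite total length. On a heavy arc $I$ we have $\omega\leq|I|$, and the lemma follows.
\end{proof}

For $\xi\in SN$, let $\omega(\xi)$ be the smaller of the values of $\omega$ at the two endpoints in $\partial M$ of the geodesic through $\xi$. We use the construction of \S\ref{ssec:weights} with $N'=M$ and $\psi_0=-\pi$.

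\begin{lemma}\label{lem:outer}
For arbitrarily large $\tau$, there is a weight $h$ on $N$ such that
\[
h_0\geq c\tau,\qquad\|dh_0\|_{L^\infty}\leq C\tau,\qquad e^{h}\leq\omega^{-1},\qquad|d\hh|\leq C\tau\,\omega^{-2},
\]
where $c,C>0$ are independent of $\tau$.
\end{lemma}

\begin{proof}
Fix $j_0\geq1$ such that $\{\omega\leq2^{-j_0}\}$ lies in the interior of $A$. Since $\omega$ is Lipschitz, for $j\geq j_0$ there are smooth functions $0\leq a_j\leq1$ on $\partial M$ such that
\[
a_j=1\text{ on }\{\omega\leq2^{-j-1}\},\qquad\supp a_j\subset\{\omega\leq2^{-j}\},\qquad\|a_j\|_{C^2}\leq C4^j .
\]
Put $a=\sum_{j=j_0}^na_j$, $h=h^a$ and $\tau=\|a\|_{L^1}$. By Lemma \ref{lem:dyadic}, $\tau\to\infty$ as $n\to\infty$.

The first two bounds follow from \eqref{eq:average} and Lemma \ref{lem:weight}. The third follows from $a\leq\log_2(1/\omega)$ and $\beta\leq\frac14$.

For the last bound, let $\hh^j$ be the completion of $h^{a_j}$, and fix $\xi\in S_x$ with $\omega(\xi)>0$. We have $\|\hh^j\|_{C^1}\leq C\|h^{a_j}\|_{C^2}\leq C4^j$. So the indices with $2^{-j}>\omega(\xi)/2$ contribute at most $C\omega(\xi)^{-2}$ to $|d\hh(\xi)|$.

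For the other indices, both endpoints of the geodesic through $\xi$ are at distance at least $\omega(\xi)/2$ from $\supp a_j$. Since $J$ is bounded below, $\pm\xi$ are then at distance at least $c\,\omega(\xi)$ from $\xi(s,x)$ for all $s\in\supp a_j$. Identify the fibers with the unit circle by means of an orthonormal frame. Near $\xi$, the Herglotz formula reads
\[
\hh^j(x,\xi)=\frac1\pi\int_A\frac{\xi(s,x)^2+\xi^2}{\xi(s,x)^2-\xi^2}\;a_j(s)\,\beta(\psi(s,x))\,J(s,x)\,ds .
\]
Differentiating in $(x,\xi)$ gives $|d\hh^j(\xi)|\leq C\omega(\xi)^{-2}\|a_j\|_{L^1}$. It remains to sum over $j$.
\end{proof}

\subsection{The boundary error}

Fix $W\in\mc A(M,g_1)$. Over $\partial M$, and over the region where the two metrics agree, we may regard $W$ as a function $w$ on the unit tangent bundle of $g_2$. It is fiberwise holomorphic, and it is a first integral over that region. In particular, $w$ is a smooth fiberwise holomorphic function on $\partial SN$.

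For an oriented maximal geodesic $\gamma$ of $M$, let $D(\gamma)$ be the value of $w$ at its final velocity minus the value at its initial velocity. We must prove that $D=0$.

By Theorem \ref{thm:known}(b), there is a first integral $W'$ of $g_2$ with boundary value $\frac12(w+w\circ\alpha_2)$ on $\partial SM$. Define
\[
R=W'-w\quad\text{on }\partial SN .
\]
The function $w$ is constant along the parts of a geodesic lying outside $N$. Hence $R=\frac12D$ at incoming vectors of $\partial SN$, and $R=-\frac12D$ at outgoing ones.

\begin{lemma}\label{lem:error}
On $\partial SN$, we have $|R|+|dR|\leq C\omega^3$.
\end{lemma}

\begin{proof}
Since $R$ is smooth, only small values of $\omega$ need attention. The corresponding geodesics meet $N$ and have an endpoint $s\in A$. Their other endpoint $y$ stays at a positive distance from $s$. They are thus uniformly transverse to $\partial M$, and $(s,y)$ depends smoothly on the vector in $\partial SN$.

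For both metrics, the velocities at the ends of the chord joining $s$ and $y$ are given by the same smooth function of $(s,y,\partial_sd_{g_i},\partial_yd_{g_i})$. Moreover, $w$ takes equal values at the two ends of the $g_1$-chord. Therefore $D$ and its first derivatives in $(s,y)$ are bounded by a constant times the derivatives of $d_{g_1}-d_{g_2}$ of orders one and two.

As a function of $s$, the difference $d_{g_1}-d_{g_2}$ vanishes on $E$, and so do all its derivatives in $y$. By the definition of $\omega$ and Rolle's theorem, its derivatives of order at most two are $O(\omega(s)^3)$. This proves the estimate at vectors transverse to $\partial N$. It extends to the others by continuity.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Proposition \ref{prop:global}]
Let $h$ be given by Lemma \ref{lem:outer}. By Lemma \ref{lem:error},
\[
\|e^{\hh}R\|_{H^1(\partial SN)}\leq C\tau .
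\]
Apply Proposition \ref{prop:estimate} to $W'$ on $N$. Since $w$ is fiberwise holomorphic, $U=(e^{\hh}R)_{<0}$ on $\partial SN$. Hence $\|F\|\leq C\tau^2$.

The function $Q=W'-e^{-\hh}U$ satisfies
\[
XQ=-e^{-\hh}F\ \text{ on }SN,\qquad Q=w+e^{-\hh}(e^{\hh}R)_{\geq0}\ \text{ on }\partial SN .
\]
Let $\chi$ be any first integral on $SN$, and put $b=(e^{-\hh}\chi)_{\leq1}$. Apply \eqref{eq:green} to $Q\chi$. The functions $F$ and $\langle\xi,\nu\rangle(e^{\hh}R)_{\geq0}$ have no modes below $-1$, so we obtain
\[
\int_{\partial SN}\langle\xi,\nu\rangle\,w\chi=-\int_{SN}Fb-\int_{\partial SN}\langle\xi,\nu\rangle\,(e^{\hh}R)_{\geq0}\,b .
\]
By Lemma \ref{lem:decay}, $b=O(\tau^{-3})$ in $L^2$ on each fiber, uniformly over $N$. The right side is therefore $O(\tau^{-1})$. The left side does not depend on $\tau$, so it vanishes.

The scattering relation of $N$ preserves the measure $|\langle\xi,\nu\rangle|\,d\xi$ on $\partial SN$. We have thus shown that
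\[
\int_{\{\langle\xi,\nu\rangle<0\}}D\,\chi\,|\langle\xi,\nu\rangle|=0 .
\]
The restriction of $\chi$ to the incoming vectors can be any smooth function with compact support. Hence $D=0$ on the geodesics meeting the interior of $N$. The remaining geodesics lie in the region where $g_1=g_2$, so $D=0$ on them as well.
\end{proof}

\end{document}
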